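\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathcal{E}}
\def\F{\mathcal{F}}
\def\N{\mathcal{N}}
\def\Pc{\mathcal{P}}
\def\Rc{\mathcal{R}}
\def\A{\mathcal{A}}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Large Alfv\'en waves]{On the stability of large Alfv\'en waves in ideal magnetohydrodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The ideal incompressible MHD system in three dimensions has exact traveling waves of every shape and size. Small localized waves are known to be globally stable, because counter-propagating waves separate. A large wave, however, can capture a perturbation, and it keeps regenerating the perturbation upstream through the pressure. We prove that a generic compactly supported Alfv\'en wave, of any amplitude, is globally nonlinearly stable if and only if it has no bounded magnetic field line. Every such wave, generic or not, is stable if its amplitude is less than one third of the background field.
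\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
An ideal incompressible conducting fluid in $\R^3$ is described by the system
\begin{equation}\label{MHD}
\begin{split}
\partial_tu+u\cdot\nabla u+\nabla p&=B\cdot\nabla B,\\
\partial_tB+u\cdot\nabla B&=B\cdot\nabla u,\qquad \dv u=\dv B=0.
\end{split}
\end{equation}
Here $u$ is the velocity, $B$ is the magnetic field and $p$ is the total pressure. Let $e=(0,0,1)$. For every divergence-free field $b$, however large, the formula
\begin{equation}\label{wave}
B=e+b(x\pm te),\qquad u=\pm b(x\pm te),\qquad p=0
\end{equation}
gives an exact solution, called an \emph{Alfv\'en wave} \cite{Alf}. In its own frame it is a steady state with $u=\pm B$. In 1956, Chandrasekhar \cite{Ch} showed that these steady states have no exponentially growing linear modes. We study whether they are stable for the nonlinear equations. Let us first recall what is known.

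\medskip

For small waves the answer is yes. Bardos, Sulem and Sulem \cite{BSS} constructed global solutions near $(u,B)=(0,e)$ in weighted H\"older spaces. He, Xu and Yu \cite{HXY} and Cai and Lei \cite{CL} gave proofs by weighted energy estimates, uniformly in a small dissipation, and Wei and Zhang \cite{WZ} allowed the viscosity and the resistivity to differ. The theory now includes the rigidity of scattering fields \cite{LY} and two-dimensional free boundary problems, see \cite{Cai} and its references. In all these works the whole disturbance is small compared with the background field.

Much less is known for large disturbances. The global results of He, Huang and Wang \cite{HHW} and of Jiang, Ren and Zhou \cite{JRZ} allow certain large data, but they rely on viscosity and resistivity. For the ideal system, Abe \cite{Abe} proved the orbital stability of a particular force-free field among axisymmetric weak solutions. To our knowledge, it has remained open whether a small smooth perturbation of a large localized Alfv\'en wave stays smooth for all time.

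\medskip

The mechanism of the small data theory appears in its simplest form in the work of Luli, Yang and Yu \cite{LYY} on one-dimensional wave equations with null conditions. They give each family of waves a positive weight which grows away from its center, and they control the weighted flux of each family across the characteristics of the other. Only opposite families interact, so the nonlinearity decays although the waves do not. In this paper we prove estimates of this type on a large Alfv\'en wave, and we determine exactly the waves for which they hold.

\bigskip

We turn to the precise statement. In the Els\"asser variables $z_\pm=u\pm(B-e)$, the system \eqref{MHD} reads
\begin{equation}\label{main equation}
\partial_tz_\pm+(z_\mp\mp e)\cdot\nabla z_\pm+\nabla p=0,\qquad \dv z_\pm=0.
\end{equation}
Let $\Pc_R$ be the space of smooth real divergence-free fields supported in $\{|x|\le R\}$, with the $C^\infty$ topology. Its elements are called \emph{profiles}. If $b_+,b_-\in\Pc_R$, then
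\begin{equation*}
z_\pm=\pm2b_\pm(x\pm te)
\end{equation*}
solves \eqref{main equation} for $t\ge R$. It consists of two waves moving apart. When $b_-=0$, it is the single wave \eqref{wave} and it is a solution for all $t$.

A profile $b$ is \emph{trapping} if $e+b$ has an integral curve which is bounded for all time. Otherwise it is \emph{non-trapping}. A \emph{bound state} of $b$ is a nonzero divergence-free field $\psi\in H^1(\R^3;\mathbb{C}^3)$ such that
\begin{equation*}
(e+b)\cdot\nabla\psi+\nabla q=i\mu\psi\qquad\text{for some }\mu\in\R\text{ and some }\nabla q\in L^2 .
\end{equation*}
A non-trapping profile without bound states is called \emph{admissible}. We write $\jb{x}=(1+|x|^2)^{1/2}$ and $\|f\|_{X^k}=\|\jb{x}^\sigma f\|_{H^k(\R^3)}$.

\begin{theorem}\label{main theorem}
Fix an integer $k\ge4$, a number $1<\sigma<\frac32$ and $R>0$.

\smallskip
\noindent{\rm(1)} Let $b_+,b_-\in\Pc_R$ be admissible. There are $\varepsilon_0>0$, $C>0$ and $T_0\ge0$, with $T_0=0$ if $b_-=0$, which have the following property. Let $T\ge T_0$ and
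\begin{equation*}
z_\pm(T,x)=(\pm2b_\pm+f_\pm)(x\pm Te),
\end{equation*}
where $\dv f_\pm=0$ and $\varepsilon:=\|f_+\|_{X^k}+\|f_-\|_{X^k}\le\varepsilon_0$. Then the solution of \eqref{main equation} exists for all $t\ge T$, and $w_\pm=z_\pm\mp2b_\pm(x\pm te)$ satisfy
\begin{equation}\label{main estimate}
\sup_{t\ge T}\big\|\jb{x\pm te}^\sigma w_\pm\big\|_{H^k}
+\Big\|\frac{\jb{x\pm te}^\sigma}{\jb{x_3\mp t}^{\sigma/2}}\,w_\pm\Big\|_{L^2([T,\infty);H^k)}\le C\varepsilon .
\end{equation}
Moreover, there are fields $z_\pm^\infty$ such that
\begin{equation*}
\|z_\pm(t,\cdot\mp te)-z^\infty_\pm\|_{H^{k-1}}\le C\varepsilon\jb{t}^{1-\sigma}.
\end{equation*}

\noindent{\rm(2)} The non-trapping profiles form an open subset of $\Pc_R$, and the admissible profiles are open and dense in it. Every profile with $\sup|b|<\frac13$ is admissible.

\smallskip
\noindent{\rm(3)} Let $b_-=0$ and $T=0$. If $b_+$ is trapping, then for every $\eta>0$ there are smooth data with $\varepsilon\le\eta$ and a time $t_0$ such that the solution is smooth on $[0,t_0]$ and $\|w_-(t_0)\|_{H^k}\ge\eta^{-1}$. If $b_+$ is non-trapping and has a bound state, then the conclusion of {\rm(1)} fails for every choice of $\varepsilon_0$ and $C$.
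\end{theorem}

Thus a single wave satisfies (1) exactly when it is admissible. Outside a nowhere dense set of profiles, it is stable exactly when all its field lines escape to infinity.

\begin{remark}
The condition $\sup|b|<\frac13$ does not restrict the energy, the vorticity or the length of the wave. Stable waves can also have arbitrarily large amplitude and reversed magnetic field. Indeed, the push-forward of $e$ by any volume preserving diffeomorphism equal to the identity outside a ball has no bounded field line, and part {\rm(2)} applies. We do not know whether a non-trapping profile with a bound state exists.
\end{remark}

Let us describe the proof. In the frame of the wave $b=b_+$, the opposite family solves, to first order,
\begin{equation}\label{linearized}
\partial_tw+V\cdot\nabla w=\nabla\Delta^{-1}\dv(w\cdot\nabla V),\qquad V=2(e+b).
\end{equation}
If $b$ is non-trapping, the left hand side carries $w$ out of the wave in a bounded time, and we can transport the weights of \cite{LYY} along the field lines. The right hand side is neither small nor compact, and it acts upstream, so $w$ never leaves the wave completely. We split it into a part of very short range and a smoothing part. The first cannot move information against the flow, and a steep ghost weight absorbs it. The second is compact and leads to a Fredholm alternative. Conservation of energy shows that bound states are the only obstruction. In their absence we recover the weighted energy and flux estimates, and the nonlinear terms are then bounded by separation, as in \cite{LYY}. To remove a bound state, we change $b$ in a tiny ball. This forces the state to radiate along the field line through the ball.

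Several tools come from earlier work. Ghost weights are due to Alinhac \cite{Ali} and were used for \eqref{main equation} in \cite{CL}. The Newtonian kernel is split into near and far parts in \cite{HXY}. Our reduction to a Volterra equation is modeled on linear Landau damping \cite{MV}. The generic absence of embedded eigenvalues is a principle of Agmon, Herbst and Skibsted \cite{AHS}. The instability proof combines geometric optics \cite{FV,LH} with the idea of Koch \cite{Ko} that unbounded stretching causes instability in high norms.

\section{Preliminaries: the geometry of the field lines and linear estimates}

In this section $b\in\Pc_R$ is non-trapping and $V=2(e+b)$. We denote the flow of $V$ by $\varphi_t$, write $x=(x_\perp,x_3)$, and set
\begin{equation*}
D=\{x:\ |x_\perp|\le R,\ |x_3|\le R\}.
\end{equation*}
Implicit constants may depend on $b$, $R$, $k$ and $\sigma$, but never on a time interval.

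\begin{lemma}\label{lemma geometry}
There are volume preserving coordinates $y=y(x)$ on $\R^3$ in which $V=2\partial_{y_3}$. The maps $y(x)-x$ and $x(y)-y$ are bounded together with all their derivatives. All profiles near $b$ are non-trapping, and these bounds are locally uniform in $b$.
\end{lemma}
\begin{proof}
We have $V=2e$ for $|x|\ge R$. Hence an integral curve can enter $D$ only through the bottom and leave only through the top, and it never returns. The time it spends in $D$ is uniformly bounded. Otherwise the midpoints of longer and longer arcs would accumulate at a point whose whole orbit lies in $D$. So $\varphi_{t_1}(D)\subset\{x_3>R\}$ for some $t_1$. This condition is open in $b$ and it excludes trapping.

Every integral curve therefore crosses the plane $x_3=-R$ exactly once, and
\begin{equation*}
x(y)=\varphi_{(y_3+R)/2}(y_\perp,-R)
\end{equation*}
is a diffeomorphism. Its Jacobian is $1$, because $\dv V=0$. The difference $x(y)-y$ vanishes for $y_3\le-R$ and for $|y_\perp|\ge R$, and it is independent of $y_3$ for $y_3\ge2t_1$. The bounds follow.
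\end{proof}

We set $|f|_j^2=\sum_{|\alpha|\le j}|\partial_y^\alpha f|^2$, where the derivatives act on the Cartesian components of $f$. This is pointwise comparable to the same sum with $x$-derivatives. Every weight $m$ below satisfies $|\partial^\alpha m|\lesssim m$, so that $\|mf\|_{H^j}\approx\|m|f|_j\|_{L^2}$.

\medskip

Next we consider the pressure. Let $Q=\nabla\Delta^{-1}\dv$ and $P=1-Q$. Both are bounded on $X^0$, since $\jb{x}^{2\sigma}$ is an $A_2$ weight. If $f$ and $g$ are divergence-free, then
\begin{equation}\label{symmetry}
\dv(f\cdot\nabla g)=\partial_if_j\partial_jg_i=\partial_i\partial_j(f_ig_j),\qquad Q(f\cdot\nabla g)=Q(g\cdot\nabla f).
\end{equation}
Let $\Gamma=-1/(4\pi|x|)$. Let $\chi$ be smooth, supported in the unit ball and equal to $1$ near $0$. For $0<\delta\le1$ we write
\begin{equation*}
Q=Q_\delta+Q^\delta,\qquad Q_\delta f=\nabla\dv\big((\chi(\cdot/\delta)\Gamma)*f\big).
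\end{equation*}
The kernel of $Q^\delta$ is smooth, and its derivatives of order $j$ are $O_\delta(\jb{x}^{-3-j})$.

\begin{lemma}\label{lemma pressure}
{\rm(a)} If $m>0$ and $|\nabla\log m|\le C_*/\delta$, then $\|mQ_\delta f\|_{L^2}\le C\|mf\|_{L^2}$, where $C$ depends only on $C_*$.

\noindent{\rm(b)} Let $m=\jb{x_3-c}^{\sigma/2}\jb{x-x_0}^\sigma$, and let $f$ and $g$ be divergence-free. Uniformly in $c\in\R$ and $x_0\in\R^3$,
\begin{align}
\|mQ^\delta(f\cdot\nabla g)\|_{H^k}&\lesssim_\delta\|m\,f\otimes g\|_{L^2},\label{far}\\
\|mQ(f\cdot\nabla g)\|_{H^k}&\lesssim\|m\,\nabla f\otimes\nabla g\|_{H^{k-1}}+\|m\,f\otimes g\|_{L^2}.\label{pressure}
\end{align}
\end{lemma}
\begin{proof}
The operator $Q_1$ is bounded on $L^2$, and by scaling $Q_\delta$ has the same norm. Its kernel is supported in a ball of radius $\delta$. Decomposing $f$ over cubes of side $\delta$ gives (a).

By \eqref{symmetry}, $Q^\delta(f\cdot\nabla g)$ and its derivatives are bounded pointwise by a multiple of $\jb{x}^{-4}*|f\otimes g|$. Moreover,
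\begin{equation*}
\frac{m(x)}{m(x')}\lesssim\jb{x-x'}^{\sigma/2}+\jb{x-x'}^{3\sigma/2}\jb{x'-x_0}^{-\sigma}.
\end{equation*}
The first term produces the integrable kernel $\jb{x}^{\sigma/2-4}$. For the second, choose $r$ with $1-\frac\sigma3<\frac1r<\frac43-\frac\sigma2$. Then $1<r<2$, $\jb{x}^{3\sigma/2-4}\in L^r$ and $\jb{x}^{-\sigma}\in L^{r'}$. The inequalities of H\"older and Young give \eqref{far}. Finally,
\begin{equation*}
Q_1(f\cdot\nabla g)=\nabla(\chi\Gamma)*(\partial_if_j\partial_jg_i).
\end{equation*}
This convolution maps $L^2$ to $H^1$ and has a compactly supported kernel, which gives \eqref{pressure}.
\end{proof}

We now introduce the weighted norms. Let $I=[T,T']$ with $0\le T<T'<\infty$, and let $\Lambda=\jb{x-2te}^\sigma$. The energy, the flux and the norm for source terms are
\begin{equation*}
\begin{split}
\E_j(f)&=\sup_{t\in I}\|\Lambda f\|_{H^j},\qquad \F_j(f)=\|\jb{x_3}^{-\sigma/2}\Lambda f\|_{L^2(I;H^j)},\\
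\N_j(G)&=\|\jb{x_3}^{\sigma/2}\Lambda G\|_{L^2(I;H^j)}.
\end{split}
\end{equation*}
On $D$ we have $\Lambda\approx\jb{t}^\sigma$. Thus the flux measures decay in time inside the wave. For $M\ge1$ we use the multiplier $\rho^2$, where
\begin{equation*}
\rho=\jb{y-2te}^\sigma\exp\Big(-M\int_0^{y_3}\jb{r}^{-\sigma}dr\Big).
\end{equation*}
Since $\sigma>1$, we have $\rho\approx_M\Lambda$.

\begin{lemma}\label{lemma transport}
Let $j\in\{0,k\}$. Let $h$ be divergence-free with $\sup_I\|h\|_{X^k}\le\eta$, and let $\partial_tf+(V+h)\cdot\nabla f=G$. Then for $t\in I$,
\begin{equation}\label{energy inequality}
\begin{split}
&\int\rho^2|f|_j^2(t)+4M\int_T^t\!\!\int\jb{y_3}^{-\sigma}\rho^2|f|_j^2\\
&\qquad\le\int\rho^2|f|_j^2(T)+2\int_T^t\!\!\int\rho^2|f|_j|G|_j+C_M\eta\,\F_j(f)^2 .
\end{split}
\end{equation}
\end{lemma}
\begin{proof}
In the coordinates $y$ the equation is $(\partial_t+2\partial_{y_3}+\tilde h\cdot\nabla_y)f=G$, where $\dv_y\tilde h=0$ and $\|\tilde h\|_{X^k}\lesssim\eta$. We apply $\partial_y^\alpha$, multiply by $2\rho^2\partial_y^\alpha f$ and integrate. The flux comes from the identity
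\begin{equation*}
(\partial_t+2\partial_{y_3})\rho^2=-4M\jb{y_3}^{-\sigma}\rho^2 .
\end{equation*}
Two terms contain $\tilde h$. For the first, Sobolev's inequality gives $|\tilde h\cdot\nabla_y\rho^2|\lesssim_M\eta\jb{y_3}^{-\sigma}\Lambda^2$. For the second, we use $\jb{y_3}^{\sigma/2}\le\jb{y}^\sigma\jb{y_3}^{-\sigma/2}$ and the product estimate in $H^{k-1}$ to get
\begin{equation*}
\big\|\jb{y_3}^{\sigma/2}\Lambda\,[\partial_y^\alpha,\tilde h\cdot\nabla_y]f\big\|_{L^2}\lesssim\|\tilde h\|_{X^k}\big\|\jb{y_3}^{-\sigma/2}\Lambda f\big\|_{H^j}.
\end{equation*}
Both terms contribute at most $C_M\eta\F_j(f)^2$.
\end{proof}

\bigskip

The right hand side of \eqref{linearized} depends only on the restriction of $w$ to $D$. For $g\in L^2(D)$ we put
\begin{equation*}
Lg=Q(g\cdot\nabla V),\qquad L_\delta g=Q_\delta(g\cdot\nabla V),\qquad L^\delta g=Q^\delta(g\cdot\nabla V).
\end{equation*}
On divergence-free fields, the operator
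\begin{equation*}
\A w:=P(V\cdot\nabla w)=V\cdot\nabla w-Lw
\end{equation*}
is skew-symmetric in $L^2$. A bound state is a nonzero solution of $(\lambda+\A)\psi=0$ with $\lambda\in i\R$. We call $\lambda$ its frequency.

Let $S(t)f=f\circ\varphi_{-t}$. This is a translation in $y_3$. We define
\begin{equation*}
\Rc_\pm(\lambda)f=\pm\int_0^\infty e^{\mp\lambda t}S(\pm t)f\,dt,
\end{equation*}
where $\re\lambda\ge0$ for $\Rc_+$ and $\re\lambda=0$ for $\Rc_-$. These operators solve $(\lambda+V\cdot\nabla)v=f$ by integrating from upstream and from downstream, respectively. By the Cauchy--Schwarz inequality on each field line, they are bounded from $X^0$ to $L^2(D)$. If $\lambda\in i\R$, $v\in L^2$ and $(\lambda+V\cdot\nabla)v=f\in X^0$, then
\begin{equation}\label{two sided}
v=\Rc_+(\lambda)f=\Rc_-(\lambda)f .
\end{equation}
Indeed, on almost every field line $v-\Rc_\pm f$ has constant modulus, $v$ is square integrable, and $\Rc_\pm f$ tends to zero at one end.

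Now take $\delta=1/M$. We have
\begin{equation*}
\big\|e^{\mp My_3}|S(\pm t)f|_j\big\|_{L^2}=e^{-2Mt}\big\|e^{\mp My_3}|f|_j\big\|_{L^2}.
\end{equation*}
Together with Lemma \ref{lemma pressure}(a), this gives for every $j\ge0$
\begin{equation}\label{short range}
\big\|e^{\mp My_3}|\Rc_\pm(\lambda)L_\delta g|_j\big\|_{L^2(D)}\le\frac{C_j}{M}\big\|e^{\mp My_3}|g|_j\big\|_{L^2(D)},
\end{equation}
with $C_j$ independent of $M$ and $\lambda$. On the other hand, $|L^\delta g|_j\lesssim_{\delta,j}\jb{x}^{-3}\|g\|_{L^2(D)}$, so that
\begin{equation}\label{long range}
\|\Rc_\pm(\lambda)L^\delta g\|_{H^j(D)}\lesssim_{\delta,j}\|g\|_{L^2(D)}.
\end{equation}
In particular, $\Rc_\pm(\lambda)L^\delta$ is compact on $L^2(D)$. We define operators on $L^2(D)$ by
\begin{equation*}
K(t)g=\big(S(t)Lg\big)\big|_D,\qquad \widehat K(\lambda)g=\int_0^\infty e^{-\lambda t}K(t)g\,dt=\big(\Rc_+(\lambda)Lg\big)\big|_D .
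\end{equation*}
For large $t$, the distance from $\varphi_{-t}(D)$ to $D$ is comparable to $t$. Hence
\begin{equation}\label{kernel decay}
\|K(t)\|\lesssim\jb{t}^{-3}.
\end{equation}

\begin{lemma}\label{lemma Fredholm}
{\rm(a)} For $\re\lambda\ge0$, the operator $1-\widehat K(\lambda)$ is Fredholm of index zero. For large $|\lambda|$ it has a uniformly bounded inverse.

\noindent{\rm(b)} Its kernel is trivial if $\re\lambda>0$. If $\re\lambda=0$, the nonzero elements of its kernel are exactly the restrictions to $D$ of the bound states of frequency $\lambda$.

\noindent{\rm(c)} Every bound state is smooth and satisfies $|\partial^\alpha\psi|\le C_\alpha\jb{x}^{-3}\|\psi\|_{L^2(D)}$. The constants are independent of the frequency and locally uniform in $b$.
\end{lemma}
\begin{proof}
For large $M$, \eqref{short range} shows that $1-\Rc_+(\lambda)L_\delta$ is invertible on $L^2(D)$, uniformly in $\lambda$. The remaining part $\Rc_+(\lambda)L^\delta$ is compact. It is the Laplace transform of a norm continuous and integrable family of operators, so its norm tends to zero as $|\lambda|\to\infty$. This proves (a).

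Suppose that $g=\widehat K(\lambda)g$. Then $(1-\Rc_+L_\delta)g=\Rc_+L^\delta g$. Given $j$, we take $M\ge2\max(C_0,C_j)$ and sum the Neumann series. By \eqref{short range} and \eqref{long range},
\begin{equation*}
\|g\|_{H^j(D)}\lesssim_j\|g\|_{L^2(D)}.
\end{equation*}
Define $\psi=\Rc_+(\lambda)Lg$ on all of $\R^3$. It is smooth, it equals $g$ on $D$, and $|\psi|_1\to0$ as $y_3\to-\infty$. It solves
\begin{equation*}
(\lambda+V\cdot\nabla)\psi=Q(\psi\cdot\nabla V).
\end{equation*}
When we take the divergence, the terms $\partial_iV_j\partial_j\psi_i$ cancel, and we get $(\lambda+V\cdot\nabla)\dv\psi=0$. Since $\re\lambda\ge0$, the decay upstream forces $\dv\psi=0$. We may therefore use \eqref{symmetry} to write
\begin{equation}\label{q}
Lg=-\nabla q,\qquad -\Delta q=2\partial_i\partial_j(b_i\psi_j),\qquad|\partial^\alpha q|\lesssim\jb{x}^{-3-|\alpha|}\|g\|_{L^2(D)}.
\end{equation}
In the coordinates $y$,
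\begin{equation}\label{psi formula}
\psi(y)=\frac12\int_{-\infty}^{y_3}e^{-\lambda(y_3-r)/2}(Lg)(y_\perp,r)\,dr .
\end{equation}
Thus $|\psi|\lesssim\jb{y_\perp}^{-3}$ everywhere, and the bounds in (c) hold for $y_3\le0$.

We multiply the equation by $\bar\psi$ and integrate over the slab $|x_3|\le\ell$, where $\ell>R$. This yields
\begin{equation*}
\re\lambda\int_{|x_3|\le\ell}|\psi|^2+\Big[\int_{\R^2}\big(|\psi|^2+\re(q\bar\psi_3)\big)dx_\perp\Big]_{x_3=-\ell}^{x_3=\ell}=0 .
\end{equation*}
As $\ell\to\infty$, the pressure terms and the term at $x_3=-\ell$ tend to zero. The two remaining terms are nonnegative, so they tend to zero as well. If $\re\lambda>0$, we conclude that $\psi=0$. If $\re\lambda=0$, then by \eqref{psi formula} and Fatou's lemma,
\begin{equation*}
\int_\R e^{\lambda r/2}(Lg)(y_\perp,r)\,dr=0\qquad\text{for all }y_\perp .
\end{equation*}
We can then replace $\int_{-\infty}^{y_3}$ by $-\int_{y_3}^\infty$ in \eqref{psi formula}. This gives the bounds in (c) for $y_3\ge0$. So $\psi$ is a bound state unless $g=0$.

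Conversely, a bound state satisfies $\psi=\Rc_+(\lambda)L\psi$ by \eqref{two sided}. Its restriction to $D$ is thus a nonzero element of the kernel, and the above bounds apply to it. The constants are locally uniform in $b$ by Lemma \ref{lemma geometry}.
\end{proof}

We can now prove the weighted estimate on a large wave.

\begin{lemma}\label{lemma linear}
Let $b$ be admissible. There is $\eta_0>0$ with the following property. Let $h$ and $w$ be divergence-free, with $\sup_I\|h\|_{X^k}\le\eta_0$ and $\E_k(w)<\infty$, and let
\begin{equation*}
\partial_tw+(V+h)\cdot\nabla w=Lw+G\qquad\text{on }I .
\end{equation*}
Then
\begin{equation}\label{linear estimate}
\E_k(w)+\F_k(w)\lesssim\|\Lambda w(T)\|_{H^k}+\N_k(G).
\end{equation}
\end{lemma}
\begin{proof}
We denote the right hand side of \eqref{linear estimate} by $\mathbf{D}$, and we set
\begin{equation*}
\mathbf{J}=\|\jb{t}^\sigma w\|_{L^2(I\times D)}.
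\end{equation*}

\noindent{\bf Step 1: reduction to $\mathbf J$.} We apply \eqref{energy inequality} with $j=k$ and with the source $L_\delta w+L^\delta w+G$, where $\delta=1/M$. The field $L_\delta w$ is supported within distance $1$ of $D$, and $|\nabla\log\rho|\lesssim M$. By Lemma \ref{lemma pressure}(a),
\begin{equation*}
\int\rho^2|w|_k|L_\delta w|_k\le C\int\jb{y_3}^{-\sigma}\rho^2|w|_k^2,
\end{equation*}
with $C$ independent of $M$. We fix $M\ge C$, so that the flux absorbs this term. Since $w\cdot\nabla V=2w\cdot\nabla b$, \eqref{far} gives $\N_k(L^\delta w)\lesssim\mathbf J$. Therefore
\begin{equation}\label{step one}
\E_k(w)^2+\F_k(w)^2\lesssim\mathbf D^2+\F_k(w)(\mathbf D+\mathbf J)+\eta_0\F_k(w)^2 .
\end{equation}

\noindent{\bf Step 2: the bound on $\mathbf J$.} Let $f$ solve $\partial_tf+V\cdot\nabla f=G-h\cdot\nabla w$ with $f(T)=w(T)$. We have $\N_0(h\cdot\nabla w)\lesssim\eta_0\F_k(w)$. Lemma \ref{lemma transport}, applied with $j=0$ to the unperturbed transport equation, gives
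\begin{equation}\label{free part}
\|\jb{t}^\sigma f\|_{L^2(I\times D)}\lesssim\F_0(f)\lesssim\mathbf D+\eta_0\F_k(w).
\end{equation}
By Duhamel's formula, $g=w|_D$ solves the Volterra equation
\begin{equation}\label{Volterra}
g(t)-\int_T^tK(t-t')g(t')\,dt'=f(t)|_D .
\end{equation}
Since $b$ is admissible, Lemma \ref{lemma Fredholm} shows that $1-\widehat K(\lambda)$ is invertible for all $\re\lambda\ge0$. By \eqref{kernel decay}, the inverse is continuous on this half plane and analytic inside. It is bounded by Lemma \ref{lemma Fredholm}(a). By the theorems of Plancherel and Paley--Wiener, the solution operator of \eqref{Volterra} is bounded on $L^2(I\times D)$, uniformly in $I$.

To insert the weight, let $\omega(t)=\jb{\kappa t}^\sigma$ with $0<\kappa<1$. Then
\begin{equation*}
\Big|\frac{\omega(t)}{\omega(t')}-1\Big|\lesssim\kappa\jb{t-t'}^\sigma .
\end{equation*}
The function $\jb{t}^\sigma\|K(t)\|$ is integrable. So $\omega g$ solves \eqref{Volterra} with the right hand side $\omega f$, up to an error of norm $O(\kappa)\|\omega g\|_{L^2(I\times D)}$. We fix $\kappa$ small and absorb this error. With \eqref{free part}, we obtain
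\begin{equation*}
\mathbf J\lesssim\mathbf D+\eta_0\F_k(w).
\end{equation*}
We substitute this into \eqref{step one} and take $\eta_0$ small.
\end{proof}

\section{The proof of the main theorem}

We use the classical local theory for \eqref{main equation}. Divergence-free data in $H^k$ have a unique solution which is continuous in $H^k$, and it can be continued as long as its $H^3$ norm is bounded. For data in $X^k$, the $X^k$ norm stays finite and is continuous in time. This follows from the usual energy estimate with the bounded weights $\jb{x}^\sigma\jb{x/n}^{-\sigma}$, whose squares are $A_2$ weights uniformly in $n$.

\subsection*{Part (1): global stability}
We work in the frame of the wave $b_+$, that is, we rename $x+te$ as $x$. Let $V=2(e+b_+)$ and $Y=-2b_-(x-2te)$. If $b_-\ne0$, we require $T\ge R$, so that the two waves do not overlap. By \eqref{symmetry}, the equation for $w_-$ is
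\begin{equation}\label{w equation}
\partial_tw_-+(V+w_+)\cdot\nabla w_-=Lw_-+\underbrace{Q(w_+\cdot\nabla w_-)}_{G_1}-\underbrace{P(w_+\cdot\nabla Y)}_{G_2}.
\end{equation}
Let $\E^\pm$ and $\F^\pm$ be the two norms in \eqref{main estimate}, taken over $I=[T,T']$. In the present frame, $\E^-=\E_k(w_-)$, $\F^-=\F_k(w_-)$, and
\begin{equation*}
\E^+=\sup_I\|w_+\|_{X^k},\qquad\F^+=\|\jb{x_3-2t}^{-\sigma/2}\jb{x}^\sigma w_+\|_{L^2(I;H^k)}.
\end{equation*}
We argue by continuity. Suppose that the solution exists on $I$ and that
\begin{equation}\label{bootstrap}
\E^++\E^-\le\eta,
\end{equation}
where $\eta$ is small enough for Lemma \ref{lemma linear} to apply with $h=w_+$. We estimate the two source terms.

\medskip

\noindent{\bf The term $G_1$.} The weight in $\N_k$ satisfies
\begin{equation*}
\jb{x_3}^{\sigma/2}\Lambda\le\jb{x}^\sigma\cdot\jb{x_3}^{-\sigma/2}\Lambda .
\end{equation*}
We give the first factor to $w_+$ and the second to $w_-$. By \eqref{pressure} and the product estimate in $H^{k-1}$,
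\begin{equation*}
\N_k(G_1)\lesssim\E^+\F^- .
\end{equation*}

\noindent{\bf The term $G_2$.} On the support of $Y$, the weight in $\N_k$ is comparable to $\jb{t}^{\sigma/2}$, while the weight in $\F^+$ is comparable to $\jb{t}^\sigma$. We write $P=1-Q$ and use \eqref{pressure} to get
\begin{equation*}
\N_k(G_2)\lesssim\jb{T}^{-\sigma/2}\F^+ .
\end{equation*}

\medskip

Lemma \ref{lemma linear} now bounds $w_-$. The map $z_\pm(t,x)\mapsto-z_\mp(t,-x)$ preserves \eqref{main equation}, and $b(x)\mapsto b(-x)$ preserves admissibility. So the same argument bounds $w_+$, and we have
\begin{equation}\label{closing}
\begin{split}
\E^-+\F^-&\le C_0\big(\varepsilon+\eta\F^-+\jb{T}^{-\sigma/2}\F^+\big),\\
\E^++\F^+&\le C_0\big(\varepsilon+\eta\F^++\jb{T}^{-\sigma/2}\F^-\big).
\end{split}
\end{equation}
We fix $\eta\le1/(4C_0)$. If $b_-\ne0$, we choose $T_0\ge R$ with $C_0\jb{T_0}^{-\sigma/2}\le\frac14$ and add the two inequalities. If $b_-=0$, then $G_2=0$ and the last term of the first inequality is absent. In that case we bound $w_-$ first and then $w_+$, for any $T\ge0$. In both cases,
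\begin{equation*}
\E^++\E^-+\F^++\F^-\le C_1\varepsilon,
\end{equation*}
where $C_1\ge1$ is independent of $T$ and $T'$. For $\varepsilon_0=\eta/(2C_1)$, this improves \eqref{bootstrap} by a factor of two. Hence the solution is global and \eqref{main estimate} holds.

We return to the original frame. By \eqref{main equation},
\begin{equation*}
\big\|\partial_t\big(z_\pm(t,\cdot\mp te)\big)\big\|_{H^{k-1}}\le\|z_\mp\cdot\nabla z_\pm\|_{H^{k-1}}\lesssim\varepsilon\jb{t}^{-\sigma}.
\end{equation*}
Here we used that every nonzero term of the product contains $w_+$ or $w_-$, and that $\jb{x+te}\jb{x-te}\gtrsim\jb{t}$. Integration in time gives the limits $z_\pm^\infty$ and the stated rate.

\subsection*{Part (2): admissible profiles}
Non-trapping is an open condition by Lemma \ref{lemma geometry}.

Suppose first that $\beta:=\sup|b|<\frac13$. Then $V_3\ge\frac43$, so $b$ is non-trapping. Let $\psi$ be a bound state. It solves $\lambda\psi+V\cdot\nabla\psi+\nabla q=0$ with $\lambda\in i\R$, and \eqref{q} gives $\|q\|_{L^2}\le2\beta\|\psi\|_{L^2}$. We multiply the equation by $x_3\bar\psi$ and integrate, which is justified by Lemma \ref{lemma Fredholm}(c). The real part gives
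\begin{equation*}
(1-\beta)\|\psi\|_{L^2}^2\le\int(1+b_3)|\psi|^2=-\re\int q\bar\psi_3\le2\beta\|\psi\|_{L^2}^2 .
\end{equation*}
This is impossible, so $b$ is admissible.

\medskip

For a general non-trapping $b$, let $\nu(b)$ be the dimension of the span of all its bound states. Bound states of different frequencies are orthogonal. Suppose that $b_n\to b$ and that $\psi_n$ is a bound state of $b_n$ with $\|\psi_n\|_{L^2}=1$. By Lemma \ref{lemma Fredholm}(c) and $\sigma<\frac32$, the $\psi_n$ are precompact in every $X^j$, and their frequencies are bounded. A subsequence thus converges to a bound state of $b$. Applying this to orthonormal systems, we see that $\nu$ is finite and upper semicontinuous. In particular, the admissible set $\{\nu=0\}$ is open.

To prove density, take a nonempty open set of non-trapping profiles, and choose $b$ in it with $\nu(b)$ minimal. Then $\nu$ is constant near $b$. We suppose that $b$ has a bound state $\psi$, of frequency $\lambda$, and derive a contradiction. Let $\Pi$ be the orthogonal projection onto the span of the bound states of frequency $\lambda$.

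\begin{lemma}\label{lemma persistence}
For every $\zeta\in\Pc_R$ there are divergence-free fields $v_n\in X^1$ such that
\begin{equation*}
(\lambda+\A)v_n\to(P-\Pi)(\zeta\cdot\nabla\psi)\qquad\text{in }X^0 .
\end{equation*}
\end{lemma}
\begin{proof}
For large $n$, the field $V+\zeta/n$ has $\nu(b)$ orthonormal bound states $\psi_n^i$, with frequencies $\lambda_n^i$. Along a subsequence they converge to orthonormal bound states $\psi^i$ of $b$, with frequencies $\lambda^i$. These span all bound states of $b$. We have
\begin{equation*}
(\lambda^i+\A)(-n\psi^i_n)=P(\zeta\cdot\nabla\psi_n^i)+n(\lambda_n^i-\lambda^i)\psi_n^i .
\end{equation*}
Suppose that $\lambda^i=\lambda$. By skew-symmetry, $\Pi$ annihilates the left hand side. Pairing with $\psi^i$, we see that $n(\lambda_n^i-\lambda^i)$ converges to a number $c_i$. So the right hand side converges in $X^0$ to $P(\zeta\cdot\nabla\psi^i)+c_i\psi^i$. This limit is annihilated by $\Pi$, and hence it equals $(P-\Pi)(\zeta\cdot\nabla\psi^i)$. Finally, $\psi$ is a linear combination of these $\psi^i$.
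\end{proof}

We will show that this lemma cannot hold for a suitable concentrated $\zeta$.

\medskip

\noindent{\bf Step 1: the choice of $\zeta$.} There is a point $x_0$ with $|x_0|<R$ at which the symmetric part of $\nabla\psi$ is not zero. Otherwise $\psi$ would be an infinitesimal rigid motion in the ball, and $\curl\psi$ would be constant there. Outside the ball we have $(\lambda+2\partial_3)\curl\psi=0$, so $\curl\psi=0$ there by decay. By continuity we would get $\curl\psi\equiv0$, and then $\psi=0$.

Let $A$ be the matrix defined by $A\alpha=(\alpha\cdot\nabla\psi)(x_0)$. Choose $\alpha\in\R^3$ with $\alpha\cdot A\alpha\ne0$. Choose $\xi_0\in\R^3\setminus\{0\}$ orthogonal to $\alpha$ and to $V(x_0)$. Note that $V(x_0)\ne0$, since $b$ is non-trapping. Take a real function $\phi\in C_c^\infty(\R^3)$ with $\widehat\phi(\xi_0)\ne0$, and set
\begin{equation*}
\zeta_0=\nabla\phi\times(\alpha\times\xi_0),\qquad\zeta=\Delta\zeta_0,\qquad F=P(A\zeta)=(\Delta-\nabla\dv)(A\zeta_0).
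\end{equation*}
The fields $\zeta$ and $F$ are divergence-free and compactly supported. The vector $\widehat\zeta(\xi_0)$ is a nonzero multiple of $\alpha$, and $\alpha\perp\xi_0$. Hence $\alpha\cdot\widehat F(\xi_0)$ is a nonzero multiple of $\alpha\cdot A\alpha$. Since $\xi_0\perp V(x_0)$, it follows that
\begin{equation}\label{X ray}
F^\sharp(X):=\int_\R F\big(X+\tau V(x_0)\big)\,d\tau\quad\text{does not vanish identically.}
\end{equation}

For small $r>0$, let $\zeta_r=r^{-2}\zeta((x-x_0)/r)$ and $F_r=r^{-2}F((x-x_0)/r)$. Then $\zeta_r\in\Pc_R$. Freezing $\nabla\psi$ at $x_0$, we find
\begin{equation*}
\|P(\zeta_r\cdot\nabla\psi)-F_r\|_{X^0}\lesssim r^{1/2},\qquad\|\Pi(\zeta_r\cdot\nabla\psi)\|_{X^0}\lesssim\|\zeta_r\|_{L^1}\lesssim r .
\end{equation*}
By Lemma \ref{lemma persistence}, there are divergence-free $v_r\in X^1$ with $(\lambda+\A)v_r=F_r+o(1)$ in $X^0$ as $r\to0$. By \eqref{two sided}, for both signs,
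\begin{equation}\label{both directions}
v_r=\Rc_\pm Lv_r+\Rc_\pm F_r+o(1)\qquad\text{in }L^2(D).
\end{equation}
After subtracting a bound state, we may assume that $v_r|_D$ is orthogonal to the kernel of $1-\widehat K(\lambda)$.

\medskip

\noindent{\bf Step 2: the radiation of $F_r$.} Let $s=y_3-y_3(x_0)$. The field $\Rc_\pm F_r$ has size $O(r^{-1})$. It is supported where $|y_\perp-y_\perp(x_0)|\le Cr$ and $\pm s\ge-Cr$. Hence it is bounded in $L^2(D)$, it tends weakly to zero, and
\begin{equation}\label{upper}
\limsup_{r\to0}\|e^{\mp Ms}\Rc_\pm F_r\|_{L^2(D)}\le CM^{-1/2},
\end{equation}
with $C$ independent of $M$. Now consider the field line through $x_0+rX$, where $X\perp V(x_0)$ is bounded. Downstream of the support of $F_r$, we have on this line
\begin{equation*}
|\Rc_+F_r|=r^{-1}\big(|F^\sharp(X)|+O(r)\big).
\end{equation*}
These lines stay in $D$ for a time bounded from below. By \eqref{X ray},
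\begin{equation}\label{lower}
\liminf_{r\to0}\|\Rc_+F_r\|_{L^2(D)}>0 .
\end{equation}

\noindent{\bf Step 3: the contradiction.} The operator $1-\widehat K(\lambda)$ is Fredholm, so \eqref{both directions} with the upper sign shows that $v_r$ is bounded in $L^2(D)$. Every weak limit lies in the kernel and is orthogonal to it. Hence $v_r$ tends weakly to zero. By compactness, $\Rc_\pm L^\delta v_r\to0$ in $L^2(D)$ for each fixed $\delta=1/M$. For large $M$, \eqref{short range}, \eqref{both directions} and \eqref{upper} then give
\begin{equation*}
\limsup_{r\to0}\|e^{\mp Ms}v_r\|_{L^2(D)}\le2CM^{-1/2}.
\end{equation*}
At every point, one of the two weights is at least $1$. Letting $M\to\infty$, we conclude that $v_r\to0$ in $L^2(D)$. By \eqref{both directions}, $\Rc_+F_r\to0$ in $L^2(D)$, which contradicts \eqref{lower}. Therefore $\nu(b)=0$, and the admissible profiles are dense.

\subsection*{Part (3): necessity of the conditions}
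We work again in the frame of the wave, with $V=2(e+b_+)$ and $b_-=0$. The flow $\varphi_t$ and the skew-symmetric operator $\A$ are defined whether or not $b_+$ is trapping. The equations are
\begin{equation}\label{one wave}
\partial_tw_-+\A w_-=-P(w_+\cdot\nabla w_-),\qquad\partial_tw_+=-P\big(w_-\cdot\nabla(V+w_+)\big).
\end{equation}
For $w=(w_+,w_-)$, the usual energy estimates read
\begin{equation}\label{Gronwall}
\frac{d}{dt}\|w\|_{L^2}\lesssim\|w\|_{L^2},\qquad\frac{d}{dt}\|w\|_{H^3}\lesssim\|w\|_{H^3}+\|w\|_{H^3}^2 .
\end{equation}

\noindent{\bf Case 1: $b_+$ is trapping.} The ball $\{|x|<2R\}$ contains a point with a bounded orbit and a point whose orbit escapes. So $\nabla\varphi_t$ is not bounded on this ball uniformly in $t\ge0$. Its determinant is $1$, so its inverse is not bounded either. Given $\ell>1$, we can thus choose $t_0>0$ and a unit vector $\xi_0$ such that
\begin{equation*}
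\theta(t,x)=\xi_0\cdot\varphi_{-t}(x),\qquad\xi=\nabla\theta
\end{equation*}
satisfy $|\xi(t_0,\cdot)|>\ell$ on $\varphi_{t_0}(U)$, for some nonempty open subset $U$ of the ball.

Let $D_t=\partial_t+V\cdot\nabla$. We take a real field $a(0)\in C_c^\infty(U)$ with $a(0)\perp\xi_0$ and $\|a(0)\|_{L^2}=1$, and we solve
\begin{equation*}
D_ta=\frac{\xi\cdot(a\cdot\nabla V)}{|\xi|^2}\,\xi .
\end{equation*}
Since $D_t\xi_i=-\xi_j\partial_iV_j$, we have $a\cdot\xi=0$ and $D_t|a|^2=0$. On $[0,t_0]$, as $n\to\infty$,
\begin{equation*}
W_n:=\curl\Big(\frac{i\,\xi\times a}{n|\xi|^2}\,e^{in\theta}\Big)=ae^{in\theta}+O_{L^2}(n^{-1}).
\end{equation*}
Because $D_t\theta=0$ and $D_ta$ is parallel to $\xi$, the field $D_tW_n$ is a gradient up to $O_{L^2}(n^{-1})$. Hence $(\partial_t+\A)W_n=O_{L^2}(n^{-1})$.

We choose $f_+=0$ and $f_-=c\eta n^{-k}\re W_n(0)$. Here $c>0$ depends only on $R$, $k$ and $\sigma$, and is such that $\|f_-\|_{X^k}\le\eta$ for large $n$. Since $k\ge4$, these data tend to zero in $H^3$. By \eqref{Gronwall}, for large $n$ the solution is smooth on $[0,t_0]$, with $\|w\|_{L^2}=O(n^{-k})$ and $\|w\|_{H^3}=o(1)$. Thus $\|w_+\cdot\nabla w_-\|_{L^2}=o(n^{-k})$. The $L^2$ estimate for the first equation in \eqref{one wave} gives
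\begin{equation*}
\|w_-(t_0)-c\eta n^{-k}\re W_n(t_0)\|_{L^2}=o(n^{-k}).
\end{equation*}
The $L^2$ norm of $\re W_n(t_0)$ tends to $2^{-1/2}$. By non-stationary phase, its part with frequencies below $\ell n/2$ tends to zero in $L^2$. For large $n$ we obtain
\begin{equation*}
\|w_-(t_0)\|_{H^k}\ge\tfrac12c\eta(\ell/2)^k .
\end{equation*}
This exceeds $\eta^{-1}$ if $\ell$ was chosen large enough.

\medskip

\noindent{\bf Case 2: $b_+$ is non-trapping and has a bound state $\psi$.} Let $\lambda$ be its frequency. We may assume that $\re\psi\ne0$. By Lemma \ref{lemma Fredholm}(c), $\psi\in X^k$. Take $f_+=0$ and $f_-=\tau\re\psi$. By \eqref{one wave} and \eqref{Gronwall}, as $\tau\to0$ we have $w_-/\tau\to\re(e^{\lambda t}\psi)$ in $L^2$, uniformly on bounded time intervals. If \eqref{main estimate} held, the limit would have finite flux $\F_0$ on $[0,\infty)$. This is impossible, because the limit is nonzero and periodic in time.

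Theorem \ref{main theorem} is proved.

\end{document}
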